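\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{itheorem}{Theorem}
\newtheorem*{iproposition}{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\E{\mathcal{E}}
\def\Fc{\mathcal{F}}
\def\M{\mathcal{M}}
\def\Oc{\mathcal{O}}
\def\Cc{\mathcal{C}}
\def\Vc{\mathcal{V}}
\def\Hc{\mathcal{H}}
\def\Ac{\mathcal{A}}
\def\Nc{\mathcal{N}}
\def\Gc{\mathcal{G}}
\def\Uf{\mathfrak{U}}
\def\Sf{\mathfrak{S}}
\def\g{\mathfrak{g}}
\def\Bun{\mathrm{Bun}}
\def\BC{\mathrm{BC}}
\def\Spa{\mathrm{Spa}}
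\def\GL{\mathrm{GL}}
\def\gr{\mathrm{gr}}
\def\ad{\mathrm{ad}}

\begin{document}

\title[Purity of the admissible locus]{Purity of the admissible locus and coherent cohomology of $p$-adic period domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a purity theorem for arbitrary families of $G$-bundles on the Fargues-Fontaine curve. Over a smooth Stein space the admissible locus has coherent cohomological dimension at most the semisimple rank $r$ of $G$, and its complement is empty or of codimension at most $r+1$. For basic $p$-adic period domains of simple groups both bounds are attained, and we obtain an analogue of the theorems of Schmid and Wolf. The cohomology of a vector bundle on the admissible locus is that of the flag variety below degree $r$ and vanishes above degree $r$. It is infinite dimensional in degree $r$ unless the period map is surjective, and $r$ is the largest dimension of a complete subvariety. The last section treats non-basic period domains for $\GL_n$.
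\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $G$ be a connected reductive group over a finite extension $F$ of $\Q_p$, let $\mu$ be a minuscule cocharacter, and let $[b]\in B(G,\mu)$. The flag variety $\Fc=\Fc(G,\mu)$ contains two open subspaces
\[\Fc^a\subseteq \Fc^{wa}\subseteq \Fc .\]
The weakly admissible locus $\Fc^{wa}$ of Rapoport and Zink \cite{RZ} is given by linear algebra, and this makes its cohomology accessible. See \cite{Or1}, \cite{CDHN} for \'etale cohomology and \cite{Or2}, \cite{Sp} for coherent cohomology. The image of the period map is the admissible locus $\Fc^a$, which is defined by a semistability condition on the Fargues-Fontaine curve. In this article the words ``period domain'' always refer to $\Fc^a$.

The geometry of $\Fc^a$ has mostly been studied by comparing it with $\Fc^{wa}$. After Hartl's work on $\GL_n$ \cite{Har}, the cases where the two coincide were found by Chen, Fargues and Shen \cite{CFS} for basic $b$, and by Chen \cite{Ch2} for all $b$. Shen \cite{Sh} and Wu \cite{Wu} removed the assumption that $\mu$ is minuscule. The two loci coincide only for a short list of data. Outside this list, Gleason and Louren\c{c}o \cite{GL} showed that $\Fc^a$ is connected. For basic $b$, Viehmann \cite{Vi} determined the Newton strata which meet $\Fc^{wa}$, and Mieda \cite{Mi} proved that $\Fc^a$ has no Siegel domain. We know of no earlier description of the coherent cohomology of $\Fc^a$, or of its complete subvarieties, in these cases.

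For a complex period domain both questions are governed by one integer, the dimension $s$ of a maximal compact subvariety. By Schmid \cite{Schm} and Schmid-Wolf \cite{SW}, coherent sheaves have no cohomology above degree $s$, and sufficiently negative homogeneous bundles have cohomology only in degree $s$. Our first main result says that $\Fc^a$ behaves in the same way, whether or not it equals $\Fc^{wa}$. Put $d=\dim\Fc$, and let $r$ be the $F$-rank of the adjoint group $G_{\ad}$. Note that $r$ is attached to $G$, although the group which acts on $\Fc^a$ is $J_b(F)$.

\begin{itheorem}[Theorems \ref{theo_general} and \ref{theo_basic}]
For every $b$, we have $H^i(\Fc^a,\Cc)=0$ for all $i>r$ and all coherent sheaves $\Cc$ on $\Fc^a$. Suppose moreover that $b$ is basic, $G_{\ad}$ is $F$-simple and $\mu$ is not central. Then:
\begin{enumerate}
\item $\Fc\setminus\Fc^a$ has pure codimension $r+1$;
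\item the largest dimension of a complete subvariety of $\Fc^a$ is $r$;
\item for every vector bundle $\Vc\neq0$ on $\Fc$, the map $H^i(\Fc,\Vc)\to H^i(\Fc^a,\Vc)$ is bijective for $i<r$ and injective for $i=r$. If $d>r$, then $H^r(\Fc^a,\Vc)$ is infinite dimensional.
\end{enumerate}
\end{itheorem}

The Drinfeld space has $r=0$ and the Lubin-Tate period domain has $r=d$. In Hartl's example, $G=\GL_5$ and $b$ has slope $2/5$. There $\Fc^{wa}$ is the whole six-dimensional Grassmannian, whereas $\Fc^a$ contains complete fourfolds but no complete fivefold, and has infinite dimensional cohomology exactly in degree $4$.

The upper bounds are not special to flag varieties. Our second main result holds for any family of $G$-bundles on the Fargues-Fontaine curve. It is a counterpart, for the semistable locus, of the purity theorems of de Jong-Oort \cite{dJO} and Vasiu \cite{Va} for families of $F$-crystals. Codimension one is replaced by codimension $r+1$.

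\begin{itheorem}[Theorem \ref{theo_purity}]
Let $S$ be a smooth rigid space of pure dimension $d$ carrying a family of $G$-bundles, and let $S^a$ be the locus where the bundle is geometrically trivial.
\begin{enumerate}
\item If $S$ is affinoid or Stein, coherent sheaves on $S^a$ have no cohomology above degree $r$.
\item If $S$ is partially proper, then $S\setminus S^a$ is empty or has codimension at most $r+1$.
\item If $S$ is projective, $d\geq r+2$, and $S^a$ contains an ample divisor, then $S^a=S$.
\end{enumerate}
\end{itheorem}

In particular, whenever the criterion of \cite{Ch2} gives $\Fc^a\neq\Fc^{wa}$, the difference has codimension at most $r+1$ (Corollary \ref{coro_gap}).

The bound $r$ is the dimension of the Bruhat-Tits building. The space $S^a$ carries a $G(F)$-torsor $S_\infty$, and the building resolves $S^a$ in $r$ steps by the rigid spaces $S_\infty/K$. On $S_\infty$ one obtains many functions by evaluating the universal trivialization at closed points of the curve. They take values in different untilts, and we call them period functions. They do not descend to $S_\infty/K$, but symmetric functions of their leading terms do. This is enough for the following criterion.

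\begin{iproposition}[Proposition \ref{prop_Stein}]
Let $Y$ be a smooth rigid space which is \'etale and partially proper over a quasi-Stein space $S$. Suppose that, over each affinoid of $S$, some pro-finite \'etale cover of $Y$ carries finitely many period functions with quasi-compact sublevel sets. Then $Y$ is quasi-Stein.
\end{iproposition}

As an intermediate step this shows that coherent sheaves on local Shimura varieties are acyclic, as predicted by the Stein conjecture of Hansen and Scholze (\cite{Han} Conjecture 1.10). The closest earlier work on this step is by Yang \cite{Ya}, who proved the conjecture for the basic datum with $G=\GL_n$, $n$ odd, and $\mu=(1,1,0,\dots,0)$. Like Yang, we play generators of the Hodge bundle against Pl\"ucker coordinates. The passage from infinite to finite level through an ample line bundle on a formal model goes back to Scholze \cite{Sch3}.

The lower bounds rest on two other facts. One is a rigid analytic form of Scheja's extension theorem \cite{Sj} for closed subsets which need not be analytic (Proposition \ref{prop_duality}). The other is the inequality $\langle2\rho,\nu\rangle\geq r+1$ for non-basic Newton points (Proposition \ref{prop_codim}). For split groups the number $r+1$ is familiar from minimally unstable bundles on elliptic curves (\cite{FM}, \cite{HS}).

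The article is organized as follows. Section \ref{section_families} sets up families of $G$-bundles and constructs the period functions. Section \ref{section_Stein} proves the Stein criterion, and section \ref{section_local} deals with local cohomology. The main theorems are proved in section \ref{section_main}. For non-basic $b$ and general $G$ we obtain only the upper bounds. In section \ref{section_nonbasic} we conjecture that the bound $r$ is attained in the Hodge-Newton irreducible case, and we prove this for $\GL_n$ over $\Q_p$.

\section*{Notations}
\begin{itemize}
\item $\breve F$ is the completed maximal unramified extension of $F$, and $C$ is a completed algebraic closure of $\breve F$, with maximal ideal $\mathfrak m\subset\Oc_C$ and residue field $k$. The field $C$ has a countable dense subfield.
\item A rigid space is a separated adic space locally of finite type over $C$. Flag varieties and period domains are taken over $C$. The completed residue field of a point $y$ is $\Hc(y)$. Formal models are admissible formal $\Oc_C$-schemes.
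\item The dimension of a subset of a rigid space is the supremum of the lengths of its chains of specializations, and $\dim\emptyset=-1$.
\item An open subset is \emph{wide} if it is stable under specialization. A closed subset has \emph{pure dimension} $e$ if every non-empty intersection with a wide open subset has dimension $e$.
\item A rigid space is \emph{quasi-Stein} if it is the union of an increasing sequence of affinoids, each a Weierstrass domain in the next. It is \emph{Stein} if each can also be taken relatively compact in the next. Coherent sheaves on a quasi-Stein space have no higher cohomology \cite{Ki}.
\item $G$ is a connected reductive group over $F$ with Lie algebra $\g$, and $r$ is the $F$-rank of $G_{\ad}$. For $[b]\in B(G)$ we write $\nu_b$ for the dominant Newton point and $\kappa(b)$ for the Kottwitz invariant. The half sum of the positive roots is $\rho$.
\item For a perfectoid space $T$ over $C$, $X_T$ is the relative Fargues-Fontaine curve of $T^\flat$. We put $X=X_{\Spa\, C}$, and $\infty\in X$ is the point given by $C$.
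\end{itemize}

\section{Families of $G$-bundles and period functions}\label{section_families}

\subsection{The admissible locus and its coverings}
Let $S$ be a smooth rigid space. A \emph{family of $G$-bundles} on $S$ is a morphism $\E:S^\diamond\to\Bun_G$. Its \emph{admissible locus} $S^a$ is the set of points where $\E$ is geometrically trivial. By \cite{FS} Theorem III.2.4, $S^a$ is open, and the sheaf $S_\infty$ of trivializations of $\E$ is a pro-\'etale $G(F)$-torsor over $S^a$. The subset $S^a$ is wide, since $G$-bundles over a geometric point $\Spa(L,L^+)$ do not depend on $L^+$. For a compact open subgroup $K\subset G(F)$, the map
\[\pi_K:S_K=S_\infty/K\longrightarrow S\]
is separated, \'etale and partially proper. In particular $S_K$ is a smooth rigid space.

\begin{remark}\label{remark_adjoint}
\begin{enumerate}
\item Over a geometric point, a $G$-bundle is trivial if and only if its Kottwitz invariant is zero and the induced $G_{\ad}$-bundle is trivial. The Kottwitz invariant is locally constant (\cite{FS} Theorem III.2.7). Hence we may assume that $G$ is adjoint in all our theorems.
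\item If $\beta$ is basic, there is an isomorphism $\Bun_G\simeq\Bun_{J_\beta}$ sending $\E_\beta$ to the trivial bundle. So our results apply to the semistable locus of any family on a connected base, with $r$ replaced by the semisimple $F$-rank of the relevant group $J_\beta$.
\end{enumerate}
\end{remark}

\begin{lemma}\label{lemma_building}
Suppose $G$ is adjoint. Let $\Cc$ be a coherent sheaf on $S^a$ such that $H^i(S_K,\pi_K^*\Cc)=0$ for all $i>0$ and all $K$. Then $H^i(S^a,\Cc)=0$ for $i>r$.
\end{lemma}
\begin{proof}
Let $\mathcal B_j$ be the set of $j$-simplices in the barycentric subdivision of the Bruhat-Tits building of $G$. It is empty for $j>r$. As a $G(F)$-set it is a finite union of orbits $G(F)/K_\sigma$ with $K_\sigma$ compact open. Twisting the chain complex by $S_\infty$ gives a complex of \'etale sheaves on $S^a$
\[0\to\bigoplus_{\sigma\in G(F)\backslash\mathcal B_r}\pi_{K_\sigma!}\Z\to\cdots\to\bigoplus_{\sigma\in G(F)\backslash\mathcal B_0}\pi_{K_\sigma!}\Z\to\Z\to0 .\]
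It is exact on geometric stalks because the building is contractible. \'Etale and analytic cohomology agree for coherent sheaves (\cite{dJvdP} \S3.2). Applying $R\mathrm{Hom}(-,\Cc)$, we find that $R\Gamma(S^a,\Cc)$ is computed by a complex in degrees $0\leq j\leq r$ with terms $\bigoplus_\sigma H^0(S_{K_\sigma},\pi_{K_\sigma}^*\Cc)$.
\end{proof}

\subsection{Period functions}
Let $C'$ be an untilt of $C^\flat$ over $F$. Every perfectoid space $T$ over $C$ determines a perfectoid space $T'$ over $C'$ with the same tilt, and $T\mapsto\Oc(T')$ is a v-sheaf. We identify the points and the value groups of $T$, $T^\flat$ and $T'$.

\begin{definition}
Let $Y$ be a smooth rigid space.
\begin{enumerate}
\item A \emph{tower} over $Y$ is a pro-finite \'etale torsor $\widetilde Y\to Y$ under a profinite group.
\item A \emph{period function} on $\widetilde Y$ is a section of the sheaf $T\mapsto \Oc(T')$ for some untilt $C'$.
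\item We say that $Y$ is \emph{exhausted by periods} if there are a tower $\widetilde Y$ and finitely many period functions on it, possibly for different untilts, with the following property: for each $c\in|C^\times|$, the locus where all of them have absolute value $\leq c$ is quasi-compact.
\end{enumerate}
\end{definition}

Fix a closed embedding $G\subset\mathrm{SL}(V)$. For an affinoid perfectoid space $T$ over $S$, let $\mathcal W$ be the vector bundle $\mathcal Hom(V\otimes_F\Oc,\E(V))$ on $X_T$. A closed point $z_j\in X$ gives an untilt $C_j$ of $C^\flat$. Its preimage in $X_T$ is the corresponding untilt $T_j$ of $T^\flat$.

\begin{lemma}\label{lemma_evaluation}
Suppose $S$ is quasi-compact. There is an integer $n$ such that, for any distinct closed points $z_1,\dots,z_n\in X$ and any $T$, evaluation along $T_1,\dots,T_n$ is a closed immersion of v-sheaves from $S_\infty\times_ST$ into the product over $T$ of the total spaces of the bundles $\mathcal W|_{T_j}$.
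\end{lemma}
\begin{proof}
We use \cite{FS} Proposition II.3.5 (i). It says that the sheaf of sections $\BC(\mathcal W')$ of a vector bundle $\mathcal W'$ on $X_T$ is separated over $T$, and that the sheaf $\BC(\mathcal W'[1])$ attached to $H^1$ is separated over $T$ if all slopes of $\mathcal W'$ are negative.

Let $G$ act on $\mathrm{End}(V)$ by left multiplication. The closed subscheme $G\subset\mathrm{End}(V)$ is the zero scheme of an equivariant polynomial map to some representation $V'$. Thus $S_\infty\times_ST$ is the preimage of the zero section under a map $\BC(\mathcal W)\to\BC(\E(V'))$, and it is closed in $\BC(\mathcal W)$.

The slopes of $\mathcal W$ are bounded on $S$, by semicontinuity (\cite{FS} Theorem II.2.19). Let $n$ be larger than all of them, and put $D=T_1+\dots+T_n$. All slopes of $\mathcal W(-D)$ are negative, so we have an exact sequence
\[0\to\BC(\mathcal W)\to\prod_j\mathcal W|_{T_j}\to\BC(\mathcal W(-D)[1]).\]
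The last term is separated. Hence the first map is a closed immersion.
\end{proof}

\begin{corollary}\label{coro_affinoid}
If $S$ is affinoid, then $S_K$ is exhausted by periods.
\end{corollary}
\begin{proof}
By \cite{Sch4} Lemma 15.3, there is a tower $T\to S$ which is affinoid perfectoid. Then $S_\infty\times_ST$ is a tower over $S_K$. Each $\mathcal W|_{T_j}$ is a direct summand of a free module. By Lemma \ref{lemma_evaluation}, the coordinates in these free modules are period functions with quasi-compact sublevel sets.
\end{proof}

\subsection{The flag variety}
Let $\mu$ be minuscule and $[b]\in B(G,\mu)$. The Bialynicki-Birula map identifies $\Fc=\Fc(G,\mu)$ with the space of modifications $\E_{b,x}$ of $\E_b$ at $\infty$ of type $\mu$ (\cite{CS} \S3.4). This is a family of $G$-bundles on $\Fc$. Its admissible locus is the period domain $\Fc^a$, and its coverings are the local Shimura varieties, which we denote by $\M_K$ and $\M_\infty$.

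Suppose $d=\dim\Fc>0$. The inverse of the canonical bundle $\omega$ of $\Fc$ is ample. Let $\widehat\Fc$ be the analytification of the affine cone $\mathrm{Spec}\bigoplus_{j\geq 0}H^0(\Fc,\omega^{-j})$. The complement of its vertex is the $\mathbb G_m$-torsor $\omega^\times$ of non-zero vectors in $\omega$.

\begin{lemma}\label{lemma_cone}
The map $\M_K\times_\Fc\omega^\times\to\widehat\Fc$ is \'etale and partially proper, and the preimage of every affinoid open subset is exhausted by periods.
\end{lemma}
\begin{proof}
The first assertion is clear. For the second we use the tower $\M_\infty\times_\Fc\omega^\times$.

Apply Lemma \ref{lemma_evaluation} to $S=\Fc$ with all $z_j\neq\infty$. Near $z_j$ we have $\E_{b,x}=\E_b$. So $\mathcal W|_{T_j}$ comes from a $C_j$-vector space which does not depend on $T$. The coordinates in these vector spaces are period functions $f_l$ on $\M_\infty$. Their sublevel sets are quasi-compact because $\Fc$ is quasi-compact.

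Next let $t$ be a uniformizer of $B^+_{dR}(C)$. Let $\Lambda$ and $\Lambda_x$ be the completions of $\E_b(\g)$ and $\E_{b,x}(\g)$ along $\infty$. Locally we have $\Lambda_x=g\mu(t)^{-1}\Lambda$ with $g\in G(B^+_{dR})$, and the weights of $\mu$ on $\g$ are $-1,0,1$. Therefore $t\Lambda_x\subset\Lambda$, and the image of
\[t:\Lambda_x/t\Lambda_x\longrightarrow\Lambda/t\Lambda=\g\otimes\widehat\Oc\]
is the nilradical of the parabolic subalgebra attached to $x$. This nilradical is the cotangent space of $\Fc$ at $x$. On $\M_\infty$ the source of the map is trivialized. Taking $d$-th exterior powers, we obtain finitely many sections $s_i$ of $\omega\otimes\widehat\Oc$ on $\M_\infty$ with no common zero.

Let $v$ be the tautological vector on $\omega^\times$, and consider the period functions $f_l$ and $s_i/v$. The conditions $|f_l|\leq c$ define a quasi-compact subset of $\M_\infty$. Over it, $v$ is bounded above if it lies in a given affinoid of $\widehat\Fc$, and it is bounded away from zero by the conditions $|s_i/v|\leq c$. The sublevel sets are therefore quasi-compact.
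\end{proof}

\section{A Stein criterion}\label{section_Stein}

The aim of this section is the following proposition.

\begin{proposition}\label{prop_Stein}
Let $S$ be a quasi-Stein rigid space, let $Y$ be a smooth rigid space, and let $Y\to S$ be \'etale and partially proper. Suppose that the preimage of every affinoid open subset of $S$ is exhausted by periods. Then $Y$ is quasi-Stein.
\end{proposition}

Until its proof we assume that $S$ is affinoid. We fix a tower $\widetilde Y$ with group $\Gamma$, and a finite set $\Sigma_0$ of period functions with quasi-compact sublevel sets. Let $\Sigma$ be the union of the $\Gamma$-orbits of the elements of $\Sigma_0$.

For $f\in\Sigma_0$ and an affinoid perfectoid $T$ over $\widetilde Y$, the orbit map $\Gamma\to\Oc(T')$ is continuous. So over a quasi-compact open subset of $Y$, and for any $\varepsilon>0$, there is an open normal subgroup $\Gamma'\subset\Gamma$ with
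\begin{equation}\label{eqn_continuity}
|\gamma f-f|<\varepsilon\qquad(\gamma\in\Gamma',\ f\in\Sigma).
\end{equation}
Let $c\in|C^\times|$. By (\ref{eqn_continuity}), the conditions $|f|\leq c$ for $f\in\Sigma$ reduce locally to finitely many. They are $\Gamma$-invariant, so they define the preimage of a quasi-compact open subset $Y(c)\subset Y$. These subsets cover $Y$. For a point $y\in Y$ of rank one we put
\[\psi(y)=\max\Big(1,\ \sup_{f\in\Sigma}|f(\tilde y)|\Big),\]
where $\tilde y$ is any point above $y$.

\subsection{Descent of leading terms}

\begin{lemma}\label{lemma_leading}
Let $U\subset Y$ be a quasi-compact open subset. There are an integer $m\geq1$, a finite affinoid cover $(V_\alpha)$ of $U$, and functions $g_{\alpha1},\dots,g_{\alpha q}\in\Oc(V_\alpha)$, such that the following hold at all points of rank one.
\begin{enumerate}
\item $\max_j|g_{\alpha j}|=\psi^m$ on $V_\alpha$.
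\item $|g_{\alpha j}-g_{\beta j}|<\psi^m$ on $V_\alpha\cap V_\beta$.
\item Suppose $\psi=1$ on $U$. If $\tilde y$ lies above $y\in V_\alpha$ and $f\in\Sigma$, then the residue class of $f(\tilde y)$ is integral over the $k$-algebra generated by the residue classes of the $g_{\alpha j}(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a complete algebraically closed extension $L$ of $C$, let
\[\gr L=\bigoplus_{\lambda>0}\{|a|\leq\lambda\}/\{|a|<\lambda\}\]
be its graded residue field. Write $[a]_\lambda$ for the class in degree $\lambda$ of an element with $|a|\leq\lambda$. The maps $a\mapsto a^\sharp$ identify $\gr L^\flat$ with $\gr L$, and also with $\gr L'$ for any other untilt $L'$. So the leading terms of all period functions at an $L$-valued point lie in the same ring.

Choose $\Gamma'$ as in (\ref{eqn_continuity}) over $U$, with $\varepsilon=1$. Let $f_1,\dots,f_q$ be the list formed by the constant $1$ and the translates of the elements of $\Sigma_0$ by a set of representatives of $\Gamma/\Gamma'$. Then $\psi=\max_i|f_i|$. For $y:\Spa(L,\Oc_L)\to U$ with a lift $\tilde y$, let
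\[\epsilon_j(y)\in\gr L\qquad(1\leq j\leq q)\]
be the $j$-th elementary symmetric function of the classes $[f_i(\tilde y)]_{\psi(y)}$. It has degree $\psi(y)^j$. Changing $\tilde y$ permutes these classes. Hence $\epsilon_j(y)$ depends only on $y$, and it is functorial in $L$. The $\epsilon_j(y)$ are not all zero, since the classes $[f_i(\tilde y)]_{\psi(y)}$ are not all zero.

\smallskip
\noindent\textit{Claim 1: \'Etale locally on $U$, there are analytic functions $a_i$ and $e_j$ such that $\psi=\max_i|a_i|$ and $\epsilon_j=[e_j]_{\psi^j}$.}

The tower over $U$ is covered by affinoid perfectoid objects $T=\varprojlim V_l$ of the pro-\'etale site of $U$ (\cite{Sch2} \S4). Write $T=\Spa(R,R^+)$. Apply the approximation lemma (\cite{Sch1} Corollary 6.7) in the untilt where $f_i$ takes its values. It gives $h_i\in R^\flat$ whose image under $\sharp$ in that untilt differs from $f_i$ by less than $\max(1,|f_i|)$ at every point. Thus $f_i$, $h_i$ and $h_i^\sharp\in R$ have the same class in degree $\psi$. Since $\varinjlim\Oc(V_l)$ is dense in $R$, for large $l$ there is $a_i\in\Oc(V_l)$ with $|a_i-h_i^\sharp|<1$. We take for $e_j$ the elementary symmetric functions of the $a_i$. As $T\to V_l$ is surjective for large $l$, Claim 1 follows.

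\smallskip
\noindent\textit{Claim 2: Locally on $U$ in the analytic topology, there are an integer $s\geq 0$ and analytic functions $g_j$ which represent the classes $\epsilon_j^{p^s}$.}

Let $y\in U$ be a point of any rank, and let $y'$ be a point above it in an \'etale neighbourhood as in Claim 1. Let $\eta$ and $\eta'$ be their generalizations of rank one. By the functoriality of $\epsilon_j$, all conjugates of $e_j(\eta')$ over $\Hc(\eta)$ have the same class in degree $\psi(\eta)^j$. Write the number of conjugates as $p^su$ with $p\nmid u$. Their $p^s$-th elementary symmetric function lies in $\Hc(\eta)$, and its class is
\[\binom{p^su}{p^s}\epsilon_j(\eta)^{p^s}=u\,\epsilon_j(\eta)^{p^s}.\]
The residue field of $y$ is dense in $\Hc(\eta)$. So there are a function $g_j$ near $y$ and a non-zero $\theta\in\mathfrak m$ such that
\[|g_j-e_j^{p^s}|\leq|\theta|\max_i|a_i|^{jp^s}\]
holds with strict inequality at $\eta'$. It then holds at $y'$, and on an open neighbourhood of $y'$. The image of this neighbourhood is an open neighbourhood of $y$ on which $g_j$ represents $\epsilon_j^{p^s}$. We can increase $s$ by raising $g_j$ to a power, so one $s$ serves for all $j$. This proves Claim 2.

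\smallskip
Finitely many affinoids $V_\alpha$ as in Claim 2 cover $U$, and we take the same $s$ for all of them. Put $m=q!\,p^s$ and $g_{\alpha j}=g_j^{q!/j}$. The class of $g_{\alpha j}$ in degree $\psi^m$ is $\epsilon_j^{m/j}$, which gives (1) and (2). If $\psi=1$, the residue class of each $f\in\Sigma$ is a root of the monic polynomial with coefficients $\pm\epsilon_j$. This gives (3).
\end{proof}

\subsection{Sublevel sets}
We shall use the following form of Serre's theorem. Let $\Uf$ be a quasi-compact admissible formal scheme and $0\neq\varpi\in\mathfrak m$. Suppose that $\Uf_1=\Uf\otimes\Oc_C/\varpi$ is proper over a finitely presented affine $\Oc_C/\varpi$-scheme. Let $\mathcal L$ be a line bundle on $\Uf$ which is ample on the reduced special fibre $\Uf_{red}$. Then, for $a$ large,
\begin{equation}\label{eqn_Serre}
H^1(\Uf,\mathcal L^a)=0\ \text{ and }\ \mathcal L^a\text{ is generated by its global sections.}
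\end{equation}
Indeed, on $\Uf_1$ both statements follow by descending to a noetherian subring of $\Oc_C/\varpi$ over which $\Uf_1$ is flat. The vanishing on $\Uf_1$ implies the vanishing modulo every power of $\varpi$, and it allows one to lift sections. Then one passes to the limit.

\begin{lemma}\label{lemma_affinoid}
Each $Y(c)$ is affinoid.
\end{lemma}
\begin{proof}
After multiplying the period functions by constants, we may assume $c=1$. Put $U=Y(1)$ and apply Lemma \ref{lemma_leading}. We have $\psi=1$ on $U$.

Let $\Sf$ be an affine formal model of $S$. By the flattening theorem (\cite{BL} Theorem 5.2 and Corollary 5.3), $U$ has a formal model $\Uf$ which is quasi-finite and separated over an admissible blow-up of $\Sf$. The ideal of the blow-up pulls back to an invertible open ideal $\Ac\subset\Oc_\Uf$ which is ample on $\Uf_{red}$. Any admissible blow-up of $\Uf$ again carries such an ideal, namely the product of its exceptional ideal with a high power of $\Ac$. We may therefore assume that the $V_\alpha$ come from open formal subschemes of $\Uf$ on which the $g_{\alpha j}$ are regular. By Lemma \ref{lemma_leading} (2), these functions glue on $\Uf_{red}$. They define a morphism
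\[\bar g:\Uf_{red}\longrightarrow\Sf_{red}\times\mathbb A^q_k .\]

\noindent\textit{Claim: $\bar g$ is proper.}

Let $\xi$ be a generic point of $\Uf_{red}$, and let $R$ be a valuation ring of $k(\xi)$ containing the image of $\Oc(\Sf_{red}\times\mathbb A^q_k)$. We have to show that $R$ has a centre on $\Uf_{red}$. Choose a point $\eta\in U$ of rank one which reduces to $\xi$, and extend $R$ to the residue field of $\Hc(\eta)$. Its preimage is a valuation ring $\Hc^+\subset\Oc_{\Hc(\eta)}$, and $\Spa(\Hc(\eta),\Hc^+)$ maps to $S$. Since $Y\to S$ is partially proper, we obtain a specialization $y\in Y$ of $\eta$. Valuation rings are integrally closed, so Lemma \ref{lemma_leading} (3) shows that $|f|\leq1$ at all points above $y$, for all $f\in\Sigma$. Hence $y\in U$, and the reduction of $y$ is the required centre. The Claim follows.

Choose $0\neq\varpi\in\mathfrak m$ with $\varpi\Oc_\Uf\subset\Ac$. The differences $g_{\alpha j}-g_{\beta j}$ are topologically nilpotent. So for each $n$, the functions $g_{\alpha j}^{p^s}$ glue modulo $\varpi^n$ once $s$ is large. Taking $n=1$ and using the Claim, we see that $\Uf_1$ is proper over an affine scheme. By (\ref{eqn_Serre}), $H^1(\Uf,\Ac^a)=0$ for some $a$. Multiplication by $\varpi^a$ on $\Oc_\Uf$ factors through $\Ac^a$, so
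\[\varpi^aH^1(\Uf,\Oc_\Uf)=0 .\]
It follows that the reduction modulo $\varpi$ of any global section of $\Oc_\Uf/\varpi^{a+1}$ lifts to a global section of $\Oc_\Uf$. We apply this to the $g_{\alpha j}^{p^s}$ with $s$ large. We obtain a proper morphism from $\Uf$ to the formal affine $q$-space over $\Sf$. Its generic fibre $U\to S\times\mathbb B^q$ is proper. It is also quasi-finite, because $U\to S$ is. So it is finite (\cite{Hu} Proposition 1.5.5), and $U$ is affinoid.
\end{proof}

\begin{lemma}\label{lemma_Runge}
Let $U\subset Y$ be an affinoid open subset, and let $1\leq c<c'$ be elements of $|C^\times|$. There is a Weierstrass domain $W\subset U$ with $U\cap Y(c)\subset W\subset Y(c')$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lemma_leading}. After refining the cover, one of the $g_{\alpha j}$ is a unit $u_\alpha$ on $V_\alpha$ with $|u_\alpha|=\psi^m$. Choose an admissible blow-up $\Uf$ of an affine model of $U$ such that the $V_\alpha$ come from open formal subschemes, and such that the power-bounded functions $u_\alpha/u_\beta$ and $g_{\alpha j}/u_\alpha$ are regular where they are defined. The $u_\alpha$ generate an invertible fractional ideal $\Nc$. By Lemma \ref{lemma_leading} (2), the $g_{\alpha j}$ glue to global sections of $\Nc|_{\Uf_{red}}$, and these sections generate it.

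Let $\Ac$ be the exceptional ideal of the blow-up, and choose $0\neq\varpi\in\mathfrak m$ with $\varpi\Oc_\Uf\subset\Ac$. For every $n\geq1$, the fractional ideal $\Nc^n\Ac$ is ample on $\Uf_{red}$. By (\ref{eqn_Serre}), some power $(\Nc^n\Ac)^a$ is generated by functions $h_1,\dots,h_l\in\Oc(U)$. At points of rank one this gives
\[|\varpi|^{1/mn}\,\psi\ \leq\ \max_i|h_i|^{1/mna}\ \leq\ \psi .\]
Take $n$ so large that $|\varpi|^{-1/mn}c<c'$, and let $W$ be defined by $|h_i|\leq c^{mna}$ for all $i$. The required inclusions hold on points of rank one. This suffices, because all the sets involved are quasi-compact and open.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_Stein}]
Write $S=\bigcup S_m$, where $S_m$ is a Weierstrass domain in the affinoid $S_{m+1}$. Let $Y_m$ be the preimage of $S_m$. Choose a tower and period functions on each $Y_m$, and use them to define $Y_m(c)$. For $1\leq c_m<c'_m$ put
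\[A_m=Y_m\cap Y_{m+1}(c_m),\qquad B_m=Y_m\cap Y_{m+1}(c'_m).\]
These are affinoid by Lemma \ref{lemma_affinoid}. We choose the constants inductively so that $A_m$ contains $B_{m-1}$ and all $Y_j(|p|^{-m})$ with $j\leq m$. Then the $A_m$ cover $Y$.

Apply Lemma \ref{lemma_Runge} to $B_{m+1}\subset Y_{m+1}$ and intersect the result with $Y_m$. We get a Weierstrass domain $W_m$ of $B_{m+1}$ with $A_m\subset W_m\subset B_m$. Since $W_m\subset W_{m+1}\subset B_{m+1}$, it is also a Weierstrass domain in $W_{m+1}$. Hence $Y=\bigcup W_m$ is quasi-Stein.
\end{proof}

\section{Local cohomology and cohomology with compact support}\label{section_local}

In this section $S$ is a smooth rigid space of pure dimension $d$ which is Stein or projective, and $Z\subset S$ is the complement of a wide open subset. For a vector bundle $\Vc$ on $S$ we put $\Vc^*=\Vc^\vee\otimes\omega_S$. Cohomology of $Z$ always has coefficients in the restriction to $Z$ of a sheaf of abelian groups on $S$. We recall three facts.

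\begin{enumerate}
\item[(a)] \emph{Serre duality} (\cite{vdP}, \cite{AL}; see also \cite{AGN} Theorem 5.1). If $A\subset S$ is a Stein open subset, then $H^j_c(A,\Vc^*)=0$ for $j\neq d$, and $H^d_c(A,\Vc^*)$ is the continuous dual of the Fr\'echet space $H^0(A,\Vc)$. Extension by zero is the transpose of restriction.
\item[(b)] The cohomological dimension of a spectral space is at most its dimension (\cite{Sd} Corollary 4.6). Consequently $H^j_c(Z,-)=0$ for $j>\dim Z$.
\item[(c)] Let $E$ be a Fr\'echet space of countable type over $C$. Continuous linear forms on a subspace extend to $E$, closed subspaces are weakly closed, and weakly convergent sequences converge (\cite{PS} \S4.2 and \S5.5). The spaces $H^0(A,\Vc)$ are of countable type, and this property passes to countable products, subspaces and quotients.
\end{enumerate}

\begin{proposition}\label{prop_duality}
\begin{enumerate}
\item We have $H^i_Z(S,\Vc)=0$ for $i<d-\dim Z$.
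\item If $H^{i+1}_Z(S,\Vc)=0$, then $H^{d-i}_c(Z,\Vc^*)$ embeds in the linear dual of $H^i_Z(S,\Vc)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Every wide open subset of $S$ is a union of Stein open subsets, and countably many suffice since $C$ has a countable dense subfield. Finite intersections of Stein open subsets are Stein. Choose a countable Stein cover of $S\setminus Z$, and enlarge it to a countable Stein cover of $S$. Let $K^\bullet$ be the kernel of the projection between the two \v Cech complexes of $\Vc$. It is a complex of Fr\'echet spaces of countable type, with differentials $\partial^i$, and
\[H^i(K^\bullet)=H^i_Z(S,\Vc).\]
By (a), the continuous dual of each \v Cech complex has terms $\bigoplus_IH^d_c(A_I,\Vc^*)$, where the $A_I$ are the finite intersections in the cover. By the Mayer-Vietoris spectral sequence for compact supports, these two dual complexes compute $H^{d-\bullet}_c(S\setminus Z,\Vc^*)$ and $H^{d-\bullet}_c(S,\Vc^*)$. Their quotient is the continuous dual $K'_\bullet$ of $K^\bullet$. So
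\[H_i(K'_\bullet)=H^{d-i}_c(Z,\Vc^*).\]

For (1), let $i<d-\dim Z$. By (b), $K'_\bullet$ is exact in degrees $i$ and $i-1$. Exactness in degree $i$ implies that a continuous form which kills $\mathrm{im}\,\partial^{i-1}$ also kills $\ker\partial^i$. By (c), $\mathrm{im}\,\partial^{i-1}$ is dense in $\ker\partial^i$. Exactness in degree $i-1$ implies that the injection
\[\iota:K^{i-1}/\ker\partial^{i-1}\longrightarrow K^i\]
has surjective transpose. If $\iota(x_n)\to0$, then $x_n\to0$ weakly, and so $x_n\to0$ by (c). Thus $\iota$ is a topological embedding of Fr\'echet spaces, and its image is closed. Therefore $H^i(K^\bullet)=0$.

For (2), the hypothesis implies that $\partial^i$ has closed image. By the open mapping theorem and (c), every continuous form on $K^i$ which kills $\ker\partial^i$ is the composite of $\partial^i$ with a continuous form on $K^{i+1}$. This says that the natural map from $H_i(K'_\bullet)$ to the dual of $H^i(K^\bullet)$ is injective.
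\end{proof}

\section{Purity and the cohomology of period domains}\label{section_main}

We now state the main results, beginning with arbitrary families.

\begin{theorem}\label{theo_purity}
Let $S$ be a smooth rigid space of pure dimension $d$ with a family of $G$-bundles, and put $Z=S\setminus S^a$.
\begin{enumerate}
\item If $S$ is quasi-Stein, then $H^i(S^a,\Cc)=0$ for all $i>r$ and all coherent sheaves $\Cc$ on $S^a$.
\item If $S$ is partially proper and $Z\neq\emptyset$, then $\dim Z\geq d-r-1$.
\item If $S$ is projective, $d\geq r+2$, and $S^a$ contains an ample divisor, then $Z=\emptyset$.
\end{enumerate}
\end{theorem}

In the next three statements $\mu$ is minuscule, $[b]\in B(G,\mu)$ and $d=\dim\Fc$. A \emph{complete subvariety} of $\Fc^a$ is a closed subvariety of $\Fc$ whose adic space is contained in $\Fc^a$.

\begin{theorem}\label{theo_general}
\begin{enumerate}
\item We have $H^i(\Fc^a,\Cc)=0$ for all $i>r$ and all coherent sheaves $\Cc$ on $\Fc^a$.
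\item Every complete subvariety of $\Fc^a$ has dimension at most $r$.
\item If $d\geq r+2$, then $\Fc\setminus\Fc^a$ is non-empty and connected.
\end{enumerate}
\end{theorem}

A period domain is the product of the period domains of the $F$-simple factors of $G_{\ad}$, and a factor on which $\mu$ is trivial contributes a point. We therefore state the sharp result for one factor.

\begin{theorem}\label{theo_basic}
Suppose $b$ is basic, $G_{\ad}$ is $F$-simple and $\mu$ is not central. Then $d\geq r$, and the following hold.
\begin{enumerate}
\item The set $Z=\Fc\setminus\Fc^a$ is empty if $d=r$. Otherwise it is non-empty, of pure dimension $d-r-1$.
\item The space $\Fc^a$ contains a smooth complete subvariety of dimension $r$. So both bounds in Theorem \ref{theo_general} (1), (2) are attained.
\item For every vector bundle $\Vc$ on $\Fc$, the map $H^i(\Fc,\Vc)\to H^i(\Fc^a,\Vc)$ is bijective for $i<r$ and injective for $i=r$.
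\item If $d>r$ and $\Vc\neq0$, then $H^r(\Fc^a,\Vc)$ is infinite dimensional.
\end{enumerate}
\end{theorem}

The case $d=r$ is that of a surjective period map, which was classified by Rapoport \cite{Ra}. Since $\Fc^{wa}$ is a wide open subset of $\Fc$, Theorems \ref{theo_purity} (2) and \ref{theo_basic} (1) give the following quantitative complement to \cite{CFS} and \cite{Ch2}.

\begin{corollary}\label{coro_gap}
If $\Fc^a\neq\Fc^{wa}$, then $\dim(\Fc^{wa}\setminus\Fc^a)\geq d-r-1$. Equality holds if $b$ is basic and $G_{\ad}$ is $F$-simple.
\end{corollary}

Theorem \ref{theo_basic} needs one more ingredient, which we prove at the end of the section.

\begin{proposition}\label{prop_codim}
Suppose $G$ is adjoint and $F$-simple. If $[b']\in B(G)$ is not basic and $\kappa(b')=0$, then $\langle2\rho,\nu_{b'}\rangle\geq r+1$.
\end{proposition}

By Remark \ref{remark_adjoint}, we assume in all the proofs that $G$ is adjoint.

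\begin{proof}[Proof of Theorem \ref{theo_purity}]
If $S$ is quasi-Stein, then so is every $S_K$, by Corollary \ref{coro_affinoid} and Proposition \ref{prop_Stein}. Part (1) follows from Lemma \ref{lemma_building}.

Now let $A\subset S$ be a Stein open subset. By (1) and the exact sequence of local cohomology, $H^i_{Z\cap A}(A,\omega_A)=0$ for $i\geq r+2$. Proposition \ref{prop_duality} (2) gives
\begin{equation}\label{eqn_depth}
H^j_c(Z\cap A,\Oc)=0\qquad\text{for }j\leq d-r-2 .
\end{equation}

For (2), suppose that $\dim Z\leq d-r-2$. By (\ref{eqn_depth}) and fact (b), we have $R\Gamma_c(Z\cap A,\Oc)=0$ for every Stein open subset $A$. By the Mayer-Vietoris spectral sequence, the same holds for every wide open subset of such an $A$. Let $z\in Z$ be a point of rank one, and let $A$ be a Stein neighbourhood of its closure $\overline{\{z\}}$. Comparing $A$ with the wide open subset $A\setminus\overline{\{z\}}$, we get $H^0(\overline{\{z\}},\Oc)=0$. This is absurd, because the section $1$ is not zero.

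For (3), let $A$ be the complement of the ample divisor. It is Stein and it contains the quasi-compact set $Z$. By (\ref{eqn_depth}) with $j=0$ we have $H^0(Z,\Oc)=0$, so $Z=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_general}]
We may assume $d>0$. By Lemma \ref{lemma_cone} and Proposition \ref{prop_Stein}, the space $Y=\M_K\times_\Fc\omega^\times$ is quasi-Stein. The projection $q:Y\to\M_K$ is a $\mathbb G_m$-torsor which is trivial locally in the analytic topology. Let $\Cc$ be a coherent sheaf on $\M_K$. Then $R^iq_*q^*\Cc=0$ for $i>0$, and the constant term of the Laurent expansion is a retraction of $\Cc\to q_*q^*\Cc$. So for $i>0$, the group $H^i(\M_K,\Cc)$ is a direct summand of $H^i(Y,q^*\Cc)=0$. Part (1) follows from Lemma \ref{lemma_building}.

A projective variety of dimension $m$ carries a coherent sheaf with $H^m\neq0$. So (2) follows from (1) and GAGA.

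Finally suppose $d\geq r+2$, and put $Z=\Fc\setminus\Fc^a$. It is non-empty by (2). By (1), we have $H^d_Z(\Fc,\omega)=H^d(\Fc,\omega)=C$ and $H^{d+1}_Z(\Fc,\omega)=0$. By Proposition \ref{prop_duality} (2), $H^0(Z,\Oc)$ has dimension at most one. Hence $Z$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo_basic}]
Take a simple factor of $G_C$ on which $\mu$ is non-trivial. Its rank is at least $r$, and the roots in the nilradical of a proper parabolic subgroup span its rational character space. Hence $d\geq r$.

The set $Z$ is a finite union of Newton strata $\Fc^{[b']}$, with $[b']$ non-basic and $\kappa(b')=0$. Each stratum is stable under specialization and generalization. Since $b$ is basic, we have
\[\dim\Fc^{[b']}=d-\langle2\rho,\nu_{b'}\rangle\]
for each non-empty stratum (\cite{CS} Proposition 4.2.23, \cite{CFS} \S5). Put $c=d-r$. Proposition \ref{prop_codim} gives
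\begin{equation}\label{eqn_dimZ}
\dim Z\leq c-1 .
\end{equation}
If $c>0$, then $Z\neq\emptyset$ by Theorem \ref{theo_general} (2). Part (1) now follows from (\ref{eqn_dimZ}) and from Theorem \ref{theo_purity} (2), applied to the wide open subsets of $\Fc$. By (\ref{eqn_dimZ}) and Proposition \ref{prop_duality} (1), we have $H^i_Z(\Fc,\Vc)=0$ for $i\leq r$. This proves (3).

For (2) we may assume $c>0$. Embed $\Fc$ in $\mathbb P^N$. Let $\mathbb D$ be the closed unit polydisc of dimension $c(N+1)$, viewed as a space of $c$-tuples of linear forms. The subset $\mathbb D_Z$ of tuples with a common zero on $Z$ is closed, because $\Fc$ is proper. We claim that it does not contain the Gauss point.

Suppose that it does. Over some valued field we then have a point $z\in Z$ of rank one and $c$ linear forms vanishing at $z$, whose coefficients have residue classes algebraically independent over $k$. Let $\bar z$ be the reduction of $z$ in projective space. The transcendence degree over $k$ of the residue field of $\Hc(z)$ is the dimension of the closure of $z$. So $k(\bar z)$ has transcendence degree at most $c-1$, by (\ref{eqn_dimZ}). The residue classes of the coefficients satisfy $c$ independent linear equations over $k(\bar z)$. They therefore generate a field of transcendence degree at most $(c-1)+cN<c(N+1)$. This contradiction proves the claim.

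Thus $\mathbb D\setminus\mathbb D_Z$ is open and non-empty, and its $C$-points are Zariski dense. By Bertini's theorem we can choose one of them such that the first $c-1$ forms cut out a smooth connected variety $Y'\subset\Fc$ of dimension $r+1$, and all $c$ forms cut out a smooth variety $Y\subset Y'$ of dimension $r$. Since $Y\subset\Fc^a$, this proves (2).

For (4), put $Z'=Z\cap Y'$ and $\Vc'=\Vc|_{Y'}$. By Theorem \ref{theo_general}, the set $Z'$ is not empty, $H^{r+2}_{Z'}(Y',\Vc')=0$, and the restriction
\[H^r(\Fc^a,\Vc)\longrightarrow H^r(Y'\setminus Z',\Vc')\]
is surjective. Suppose that its source is finite dimensional. Then $H^{r+1}_{Z'}(Y',\Vc')$ is finite dimensional. By Proposition \ref{prop_duality} (2) applied to $Y'$, so is $H^0(Z',\Vc'^*)$. On the other hand, $Z'$ lies in the connected smooth affine variety $Y'\setminus Y$, which has positive dimension. The algebraic sections of $\Vc'^*$ on this variety form an infinite dimensional space. This space injects into $H^0(Z',\Vc'^*)$, since a section which vanishes near a point is zero. We get a contradiction.
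\end{proof}

It remains to prove Proposition \ref{prop_codim}. The use of fractional parts below is modelled on Kottwitz's formula for the defect \cite{Kot3}.

\begin{proof}[Proof of Proposition \ref{prop_codim}]
Let $H$ be the quasi-split inner form of $G$, with a maximal torus $T$ inside a Borel subgroup, both defined over $F$. Since $H$ is adjoint, $G=J_{b^*}$ for a class $[b^*]\in H^1(F,H)=B(H)_{basic}$. Through $B(G)\simeq B(H)$, we regard $[b']$ as an element of $B(H)$ with the same Newton point and with $\kappa(b')=\kappa(b^*)$.

Let $I$ be the set of Galois orbits of absolute simple roots. For $i\in I$, let $\omega_i$ be the sum of the fundamental weights in the orbit $i$, so that $\rho=\sum_i\omega_i$. Each $\omega_i$ is Galois invariant and takes integer values on coroots. We may therefore define
\[c_i=\langle\omega_i,\kappa(b^*)\rangle\in\Q/\Z .\]
We write $\{x\}\in[0,1)$ for the fractional part of $x$.

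Consider a standard Levi subgroup $L$, given by a subset $I_L\subset I$, and a basic element of $B(L)$ whose Kottwitz invariant in $H$ is $\kappa(b^*)$. Let $\lambda\in X_*(T)$ represent its Kottwitz invariant in $L$. Its Newton point $\nu$ is the average of $\lambda$ under the Galois group and the Weyl group of $L$ (\cite{Kot1}). Put
\[y_i=\langle\omega_i,\lambda-\nu\rangle,\qquad\text{so that}\qquad\langle\omega_i,\nu\rangle\equiv c_i-y_i\pmod\Z .\]
For $i\notin I_L$ we have $y_i=0$. For $i\in I_L$ we have $y_i=\langle\omega_i^L,\lambda\rangle$, where $\omega_i^L$ is the corresponding sum of fundamental weights of $L$, taken in the span of the roots of $L$. Let $w_L$ be the longest element in the Weyl group of $L$. Then $-w_L$ induces an involution $i\mapsto i^*$ of $I_L$, and $\omega_i^L+\omega_{i^*}^L=\omega^L_i-w_L\omega^L_i$ lies in the root lattice. So $y_i+y_{i^*}\in\Z$, and hence
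\begin{equation}\label{eqn_fractional}
2\sum_{i\in I}\{-y_i\}=\#\{i\in I\mid y_i\notin\Z\}.
\end{equation}

We first apply this to $b^*$, for which $\nu=0$ and $y_i\equiv c_i$. A minimal parabolic subgroup of $G$ gives a reduction of $[b^*]\in H^1(F,H)$ to a standard Levi subgroup $L$ with $\#(I\setminus I_L)=r$. So (\ref{eqn_fractional}) gives
\begin{equation}\label{eqn_c}
2\sum_{i\in I}\{-c_i\}\leq\#I-r .
\end{equation}

Next we apply it to $b'$, with $\nu=\nu_{b'}$ and $L$ the centralizer of $\nu$. Let $a$ be the number of $i$ with $y_i\in\Z$. We have $a\geq1$ because $L\neq H$. Since $H$ is $F$-simple and $\nu$ is dominant, Galois invariant and non-zero, we have $\langle\omega_i,\nu\rangle>0$ for all $i$. The number
\[n_i=\langle\omega_i,\nu\rangle-\{-y_i\}+\{-c_i\}\]
is an integer greater than $-1$, and it is positive if $y_i\in\Z$. So $\sum_in_i\geq a$. By (\ref{eqn_fractional}) and (\ref{eqn_c}),
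\[\langle2\rho,\nu\rangle=2\sum_in_i+2\sum_i\{-y_i\}-2\sum_i\{-c_i\}\geq2a+(\#I-a)-(\#I-r)=r+a\geq r+1 .\qedhere\]
\end{proof}

\section{Complete subvarieties in the non-basic case}\label{section_nonbasic}

For non-basic $b$ the estimate (\ref{eqn_dimZ}) can fail. For example, let $G=\GL_5$ and $\mu=(1,1,0,0,0)$, and let $b$ have slopes $1/2$ and $1/3$. The planes contained in the part of slope $1/3$ are not weakly admissible, and they form a subvariety of codimension $4=r$. So a general linear section of dimension $r$ need not lie in $\Fc^a$. We still expect the bounds of Theorem \ref{theo_general} to be attained. Recall that $(G,\mu,b)$ is \emph{Hodge-Newton irreducible} if every simple coroot has a positive coefficient in $\mu^\diamond-\nu_b$, where $\mu^\diamond$ is the Galois average of $\mu$.

\begin{conjecture}
If $(G,\mu,b)$ is Hodge-Newton irreducible, then $\Fc^a$ contains a complete subvariety of dimension $r$.
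\end{conjecture}

For basic $b$ this follows from Theorem \ref{theo_basic}. We prove it for the period domains of $p$-divisible groups without additional structure.

\begin{proposition}\label{prop_GLn}
Let $G=\GL_n$ over $\Q_p$ and $\mu=(1^{(e)},0^{(n-e)})$. Suppose that all slopes of $[b]\in B(G,\mu)$ lie strictly between $0$ and $1$. Then $\Fc^a$ contains a Schubert variety of dimension $n-1$. Consequently the coherent cohomological dimension of $\Fc^a$ and the largest dimension of its complete subvarieties are both equal to $n-1$.
\end{proposition}
\begin{proof}
The points $x$ of $\Fc$ are the vector bundles $\E_x$ with $\E_b\subset\E_x\subset\E_b(\infty)$ such that $W_x=\E_x/\E_b$ has dimension $e$. They have degree zero, and $x$ is admissible if and only if $\E_x$ has no subbundle of positive degree.

The hypothesis on the slopes means that $(G,\mu,b)$ is Hodge-Newton irreducible. We use Chen's theorem on generic Mumford-Tate groups (\cite{Ch1} \S5, see also \cite{GLX}). It gives an admissible point $x_0$ over a finite extension of $\breve\Q_p$ such that the Zariski closure of the image of its crystalline representation $V$ contains $\mathrm{SL}(V)$. We have $\E_{x_0}=V\otimes\Oc_X$. Let $P\subset V_C$ be the image of $\E_b$ in the fibre of $\E_{x_0}$ at $\infty$.

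\smallskip
\noindent\textit{Claim: For every $\Q_p$-subspace $V'\subset V$, either $V'_C\cap P=0$ or $V'_C+P=V_C$.}

The subspaces for which both conditions fail form a proper closed subvariety of the Grassmannian, defined over $\Q_p$. The subspace $P$ is stable under the diagonal Galois action on $V\otimes C$. If $P$ lay on this subvariety, so would its translates under the image of the Galois group in $\GL(V)$. These translates are Zariski dense, and the Claim follows.

\smallskip
Let $Y\subset\Fc$ be the Schubert variety defined by $\dim(W_x\cap W_{x_0})\geq e-1$. It has dimension $n-1$. Let $x\neq x_0$ be a point of $Y$ with values in a complete algebraically closed extension of $C$. We extend scalars to this field, which does not affect the Claim. Put
\[\E^+=\E_x+\E_{x_0},\qquad\E^-=\E_x\cap\E_{x_0}.\]
Each of $\E_x$ and $\E_{x_0}$ has colength one in $\E^+$, and contains $\E^-$ with colength one.

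Suppose that $\Gc\subset\E_x$ is a subbundle of positive degree. Let $\Gc_0$, $\Gc^+$ and $\Gc^-$ be the subbundles of $\E_{x_0}$, $\E^+$ and $\E^-$ with the same generic fibre as $\Gc$. Then
\[1\leq\deg\Gc\leq\deg\Gc^+\leq\deg\Gc_0+1\leq1,\qquad\deg\Gc^-\geq\deg\Gc-1 .\]
So $\deg\Gc_0=0$, and $\Gc_0=V'\otimes\Oc$ for a $\Q_p$-subspace $V'$ of $V$. Moreover $\Gc^-=\Gc_0$ and $\Gc^+\neq\Gc_0$.

Let $t$ be a local equation of $\infty$, and let $s$ be a local section of $\Gc^+$ at $\infty$ which is not in $\Gc_0$. Then $ts$ lies in $\Gc_0\cap\E_b$ and not in $t\E_{x_0}$. So the fibre of $\Gc_0$ meets $P$ non-trivially. On the other hand, $\Gc_0$ and $\E_b$ are both contained in $\E^-\subsetneq\E_{x_0}$. So the fibre of $\Gc_0$ and $P$ do not span the fibre of $\E_{x_0}$. This contradicts the Claim. Hence $Y\subset\Fc^a$, and the last assertion follows from Theorem \ref{theo_general}.
\end{proof}

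\begin{thebibliography}{dJvdP}

\bibitem[AL]{AL} T. Abe, C. Lazda, \textsl{Proper pushforwards on analytic adic spaces}, arXiv:2009.05433.

\bibitem[AGN]{AGN} P. Achinger, S. Gilles, W. Nizio\l, \textsl{Compactly supported $p$-adic pro-\'etale cohomology of analytic varieties}, arXiv:2501.13651.

\bibitem[BL]{BL} S. Bosch, W. L\"utkebohmert, \textsl{Formal and rigid geometry II. Flattening techniques}, Math. Ann. 296 (1993), 403-429.

\bibitem[CS]{CS} A. Caraiani, P. Scholze, \textsl{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017), 649-766.

\bibitem[Ch1]{Ch1} M. Chen, \textsl{Composantes connexes g\'eom\'etriques de la tour des espaces de modules de groupes $p$-divisibles}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 723-764.

\bibitem[Ch2]{Ch2} M. Chen, \textsl{Fargues-Rapoport conjecture for $p$-adic period domains in the non-basic case}, J. Eur. Math. Soc. 25 (2023).

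\bibitem[CFS]{CFS} M. Chen, L. Fargues, X. Shen, \textsl{On the structure of some $p$-adic period domains}, Camb. J. Math. 9 (2021), 213-267.

\bibitem[CDHN]{CDHN} P. Colmez, G. Dospinescu, J. Hauseux, W. Nizio\l, \textsl{$p$-adic \'etale cohomology of period domains}, arXiv:2001.06809.

\bibitem[dJO]{dJO} A. J. de Jong, F. Oort, \textsl{Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. 13 (2000), 209-241.

\bibitem[dJvdP]{dJvdP} A. J. de Jong, M. van der Put, \textsl{\'Etale cohomology of rigid analytic spaces}, Doc. Math. 1 (1996), 1-56.

\bibitem[FS]{FS} L. Fargues, P. Scholze, \textsl{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FM]{FM} R. Friedman, J. W. Morgan, \textsl{Holomorphic principal bundles over elliptic curves II: the parabolic construction}, J. Differential Geom. 56 (2000), 301-379.

\bibitem[GLX]{GLX} I. Gleason, D. G. Lim, Y. Xu, \textsl{The connected components of affine Deligne-Lusztig varieties}, arXiv:2208.07195.

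\bibitem[GL]{GL} I. Gleason, J. Louren\c{c}o, \textsl{On the connectedness of $p$-adic period domains}, arXiv:2210.08625.

\bibitem[Han]{Han} D. Hansen, \textsl{On the supercuspidal cohomology of basic local Shimura varieties}, preprint.

\bibitem[Har]{Har} U. Hartl, \textsl{On a conjecture of Rapoport and Zink}, Invent. Math. 193 (2013), 627-696.

\bibitem[HS]{HS} S. Helmke, P. Slodowy, \textsl{On unstable principal bundles over elliptic curves}, Publ. Res. Inst. Math. Sci. 37 (2001), 349-395.

\bibitem[Hu]{Hu} R. Huber, \textsl{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

\bibitem[Ki]{Ki} R. Kiehl, \textsl{Theorem A und Theorem B in der nichtarchimedischen Funktionentheorie}, Invent. Math. 2 (1967), 256-273.

\bibitem[Ko1]{Kot1} R. E. Kottwitz, \textsl{Isocrystals with additional structure}, Compositio Math. 56 (1985), 201-220.

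\bibitem[Ko2]{Kot3} R. E. Kottwitz, \textsl{Dimensions of Newton strata in the adjoint quotient of reductive groups}, arXiv:math/0601196.

\bibitem[Mi]{Mi} Y. Mieda, \textsl{On Siegel domains in $p$-adic period spaces}, arXiv:2611.40359.

\bibitem[Or1]{Or1} S. Orlik, \textsl{The cohomology of period domains for reductive groups over local fields}, Invent. Math. 162 (2005), 523-549.

\bibitem[Or2]{Or2} S. Orlik, \textsl{Equivariant vector bundles on Drinfeld's upper half space}, Invent. Math. 172 (2008), 585-656.

\bibitem[PS]{PS} C. Perez-Garcia, W. H. Schikhof, \textsl{Locally convex spaces over non-Archimedean valued fields}, Cambridge University Press, 2010.

\bibitem[Ra]{Ra} M. Rapoport, \textsl{Accessible and weakly accessible period domains}, appendix to P. Scholze, \textsl{On the $p$-adic cohomology of the Lubin-Tate tower}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[RZ]{RZ} M. Rapoport, T. Zink, \textsl{Period spaces for $p$-divisible groups}, Ann. of Math. Stud. 141, Princeton University Press, 1996.

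\bibitem[Sd]{Sd} C. Scheiderer, \textsl{Quasi-augmented simplicial spaces, with an application to cohomological dimension}, J. Pure Appl. Algebra 81 (1992), 293-311.

\bibitem[Sj]{Sj} G. Scheja, \textsl{Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. 144 (1961), 345-360.

\bibitem[Schm]{Schm} W. Schmid, \textsl{Homogeneous complex manifolds and representations of semisimple Lie groups}, thesis, Berkeley, 1967.

\bibitem[SW]{SW} W. Schmid, J. A. Wolf, \textsl{A vanishing theorem for open orbits on complex flag manifolds}, Proc. Amer. Math. Soc. 92 (1984), 461-464.

\bibitem[Sch1]{Sch1} P. Scholze, \textsl{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012), 245-313.

\bibitem[Sch2]{Sch2} P. Scholze, \textsl{$p$-adic Hodge theory for rigid-analytic varieties}, Forum Math. Pi 1 (2013), e1.

\bibitem[Sch3]{Sch3} P. Scholze, \textsl{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015), 945-1066.

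\bibitem[Sch4]{Sch4} P. Scholze, \textsl{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[Sh]{Sh} X. Shen, \textsl{Harder-Narasimhan strata and $p$-adic period domains}, arXiv:1909.02230.

\bibitem[Sp]{Sp} C. Spenke, \textsl{On the sheaf cohomology of some $p$-adic period domains with coefficients in certain line bundles}, arXiv:2303.12764.

\bibitem[vdP]{vdP} M. van der Put, \textsl{Serre duality for rigid analytic spaces}, Indag. Math. (N.S.) 3 (1992), 219-235.

\bibitem[Va]{Va} A. Vasiu, \textsl{Crystalline boundedness principle}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006), 245-300.

\bibitem[Vi]{Vi} E. Viehmann, \textsl{On Newton strata in the $B^+_{dR}$-Grassmannian}, arXiv:2101.07510.

\bibitem[Wu]{Wu} J. Wu, \textsl{Fargues-Rapoport conjecture for general $p$-adic period domains in the non-basic case}, arXiv:2612.30685.

\bibitem[Ya]{Ya} J. Yang, \textsl{Steinness of the basic $\GL_n$ local Shimura tower in odd rank}, arXiv:2609.22921.

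\end{thebibliography}
\end{document}
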